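\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{sit}[thm]{}

\newcommand{\kk}{\Bbbk}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\Ga}{{\mathbb G}_{\mathrm a}}
\newcommand{\Gm}{{\mathbb G}_{\mathrm m}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\p}{\partial}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\spec}{\operatorname{Spec}}
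\newcommand{\Proj}{\operatorname{Proj}}

\title{$\Ga$-actions on complete intersection quasicones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension and codimension, the families of
quasi-smooth weighted complete intersections that have a member whose affine
cone admits an effective $\Ga$-action. The answer is one inequality on the
weights and degrees. If the largest degree $D$ is odd, it says that the number
of weights greater than $D/2$ is at least the codimension. If no three degrees
are equal, the inequality decides the question for each member of the family.
In particular, we classify the cylindrical weighted complete intersections of
codimension at most two, and those of dimension at most three.
\end{abstract}

\maketitle

\section*{Introduction}

We work over an algebraically closed field $\kk$ of characteristic zero. By the
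criterion of Kishimoto, Prokhorov and Zaidenberg \cite{KPZ}, a polarized
variety contains a polar cylinder if and only if some Veronese cone over it
carries an effective $\Ga$-action. It remains to decide when these conditions
hold, which is difficult already for cubic surfaces. The purpose of this paper
is to give a numerical criterion for weighted complete intersections, see
Theorem \ref{main} and Corollary \ref{proj}.

\begin{sit}{\bf Complete intersection quasicones.}\label{setup}
Let the coordinates $x_1,\ldots,x_N$ of $\A^N$ have positive integer weights
$w_1,\ldots,w_N$. Let $f_1,\ldots,f_c$ be weighted homogeneous polynomials of
degrees $d_1,\ldots,d_c$ without linear terms, where $c\ge1$ and
$n=N-c\ge2$. Put
$$A=\kk[x_1,\ldots,x_N]/(f_1,\ldots,f_c),\qquad V=\spec A,\qquad Y=\Proj A.$$
We call $V$ a {\em complete intersection quasicone} of {\em type} $(w;d)$ if
$df_1,\ldots,df_c$ are linearly independent at every point of
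$V\setminus\{0\}$, that is, if $Y$ is quasi-smooth. Then $V$ is a normal
variety of dimension $n$. Following \cite{KPZ}, we call $V$ {\em cylindrical}
if it has a principal open subset of the form $Z\times\A^1$. Equivalently, $V$
has an effective $\Ga$-action, or $A$ has a non-zero locally nilpotent
derivation. Otherwise $V$ is {\em rigid}.
\end{sit}

\begin{defi}\label{nu}
Let $D=\max d_m$ and
$$a=\#\{i: w_i>D/2\},\qquad b=\#\{i: w_i=D/2\},\qquad r=\#\{m: d_m=D\}.$$
We attach to the type $(w;d)$ the integer
$$\nu=a+\max\Bigl\{0,\Bigl\lfloor\frac{b-r+1}{2}\Bigr\rfloor\Bigr\}.$$
\end{defi}

Section \ref{sec-prel} contains preliminaries. In Section \ref{sec-crit} we
prove the following criterion.

\begin{thm}\label{main}
Let $V$ be a complete intersection quasicone of codimension $c$.
\begin{enumerate}
\item[(a)] If $V$ is cylindrical, then $\nu\ge c$.
\item[(b)] If $\nu\ge c$ and no three of the degrees $d_m$ are equal, then $V$
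is cylindrical.
\item[(c)] If $\nu\ge c$, then some complete intersection quasicone of the
same type as $V$ is cylindrical.
\end{enumerate}
\end{thm}

\begin{cor}\label{proj}
Let $Y$ as in \ref{setup} be well formed and polarized by $\cO_Y(1)$.
\begin{enumerate}
\item[(a)] If $Y$ contains a polar cylinder, then $\nu\ge c$ and
$\dim Y\ge2c-2$.
\item[(b)] If $c\le2$ or $\dim Y\le3$, then $Y$ contains a polar cylinder if
and only if $\nu\ge c$.
\end{enumerate}
For $\dim Y\ge3$ the word ``polar'' can be omitted.
\end{cor}

The assumption on the degrees in Theorem \ref{main}(b) cannot be removed: if
three degrees coincide, one type can contain both rigid and cylindrical
quasicones (Example \ref{quadrics}). For such types we obtain a finer necessary
condition, but not a classification of the individual members.

Let us compare this with earlier work. The anticanonical cones over smooth del
Pezzo surfaces of degree at most $3$ are rigid \cite{KPZ2,CPW}. The rigidity
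conjecture for Pham--Brieskorn hypersurfaces \cite{KZ,FZ} was proved for $n=2$
in \cite{KZ} and for $n=3$ in \cite{CDu}; see the survey \cite{Ch}. A series of
rigid quasicones with $n=3$ and $c=2$ was found in \cite{KKW}. Cylinders in
intersections of two quadrics were constructed in \cite{KPZ1,PZ}, and further
results on weighted complete intersections can be found in \cite{DKKW}. In
higher dimensions, the obstructions used for Fano varieties come from
irrationality or from the $\alpha$-invariant, see \cite{CPPZ,DKKW}. Theorem
\ref{main} needs no assumption on the dimension or the Fano index, and applies
to rational varieties as well. Its case $c=1$ already contains the
Pham--Brieskorn conjecture. For $c\ge2$ it shows that a few variables of large
weight do not suffice to produce an action: there must be room for the
equations to be linear in $c$ variables simultaneously.

The proof of (a) uses the space of Laurent series with values in $V$. A
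$\Ga$-action gives a cycle in this space which meets the polynomial curves
through a general point of $V$ along a single line. For the $\Gm$-action that
rescales the parameter, this intersection has equivariant multiplicity $1/z$.
We compute such multiplicities using a formal group law of large height in
characteristic $2$, and show that they have no poles if $\nu<c$. The products
of Euler classes that occur are analogues of those in Givental's loop space
approach to quantum cohomology \cite{Gi}. The use of formal group laws to
restrict the fixed points of an action is classical in cobordism theory; see
\cite{Hau} for the algebraic setting.

In Section \ref{sec-final} we deduce Corollary \ref{proj} and give examples.

\section{Preliminaries}\label{sec-prel}

Throughout, $V$ is a complete intersection quasicone, with the notation of
\ref{setup} and \ref{nu}.

\begin{sit}{\bf Large weights.}
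Let $W\subseteq\A^N$ be the coordinate subspace of weight $D/2$, and let
$Q\subseteq\PP(W)=\PP^{b-1}$ be the projectivization of $V\cap W$. We put
$$\ell(V)=1+\max\{\dim Z: Z\subseteq Q\text{ is a subvariety of odd degree}\},$$
and $\ell(V)=0$ if $Q$ is empty.
\end{sit}

\begin{lem}\label{weights}
\begin{enumerate}
\item[(a)] If $w_i>D/2$, then $d_m>w_i$ for all $m$. In particular, all weights
are less than $D$. If $Q\ne\emptyset$, then $d_m>D/2$ for all $m$.
\item[(b)] $Q$ is a smooth complete intersection of $r$ quadrics, empty if and
only if $b\le r$. Moreover, $a+\ell(V)\le\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $p\in V\setminus\{0\}$ have non-zero coordinates of one weight $w$
only. Since $df_m(p)\ne0$ and $f_m$ has no linear term, $d_m>w$. This applies
to the points over $Q$. It also applies to the $x_i$-axis if $w_i>D/2$, because
this axis lies in $V$.

(b) The restriction $f_m|_W$ is zero if $d_m<D$ and is a quadratic form if
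$d_m=D$. In the latter case $df_m(p)$, for $p\in W$, involves only the
coordinates of weight $D/2$. This gives the first assertion. By the Lefschetz
hyperplane theorem, a subvariety of $Q$ of dimension greater than
$\frac12\dim Q$ has degree divisible by $\deg Q=2^r$. Hence
$\ell(V)\le1+\lfloor(b-r-1)/2\rfloor$ if $Q\ne\emptyset$.
\end{proof}

\begin{sit}{\bf A homology theory of height $h$.}\label{theory}
Let $\Omega_*$ be algebraic cobordism \cite{LM}, with coefficient ring the
Lazard ring $\LL=\bigoplus_{i\ge0}\LL_i$. The Honda formal group law of height
$h$ over $\F_2$ is the reduction of the law with logarithm
$\sum_{i\ge0}z^{2^{hi}}/2^i$, see \cite{Haz}. It is additive modulo terms of
degree $2^h$, so its classifying map $\LL\to\F_2$ kills $\LL_i$ for
$0<i<2^h-1$. Let $[j]\in\F_2[[z]]$ be its $j$-series. Since $[2]=z^{2^h}$, for
$j\ge1$ the series $[j]$ has order
\begin{equation}\label{order}
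o(j)=2^{h\,v_2(j)},
\end{equation}
where $v_2$ is the $2$-adic valuation.

Let $T=\Gm$ and fix an integer $L\ge1$. For a $T$-stable locally closed
subscheme $Z$ of a representation of $T$ we put
$$Z_T=\bigl(Z\times(\A^L\setminus\{0\})\bigr)/T,\qquad
K(Z)=\Omega_*(Z_T)\otimes_\LL\F_2 .$$
We use the following standard facts \cite[Ch.~3, \S4.4, \S6.6]{LM}.
\begin{enumerate}
\item[(i)] There are projective push-forwards, smooth pull-backs, and refined
Gysin maps along regular embeddings. The Gysin maps are functorial, commute
with each other and with the other two operations, and agree with ordinary
pull-backs in transversal situations.
\item[(ii)] For $Z'\subseteq Z$ closed and $T$-stable,
$K(Z')\to K(Z)\to K(Z\setminus Z')\to0$ is exact.
\item[(iii)] The pull-back to a torsor under a vector bundle is an isomorphism,
and the projective bundle formula holds. So $K(E)=\F_2[z]/(z^L)$ for every
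representation $E$, where $z$ is the first Chern class of the character of
weight $1$.
\item[(iv)] An equivariant map $\varphi:Z\to E$ to a representation gives a
Gysin map $\varphi^!:K(Z)\to K(\varphi^{-1}(0))$. Its composition with the
push-forward to $Z$ is multiplication by the Euler class $\eu(E)=\prod[j]$,
where $j$ runs over the weights of $E$.
\item[(v)] The $\LL$-module $\Omega_*(X)$ is generated by the classes of
resolutions of the closed subvarieties of $X$.
\end{enumerate}
\end{sit}

\begin{lem}\label{half}
Let $2^h>N+1$, and let $T$ act on $W$ with weight $q\ge1$. Then the image of
$K(V\cap W)\to K(W)$ consists of multiples of $[q]^{b-\ell(V)}$.
\end{lem}

\begin{proof}
We may assume $b>0$. By (ii) and (iv), $K(W\setminus\{0\})=K(W)/([q]^b)$, so we
may remove the origin. The scheme $((V\cap W)\setminus\{0\})_T$ is the
complement of the zero section in a line bundle on $Q\times\PP^{L-1}$. By (ii),
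(iii) and (v), the $\F_2[z]$-module $K((V\cap W)\setminus\{0\})$ is generated
by the pull-backs of resolutions of subvarieties $Z\subseteq Q$. If $\dim Z=s$,
the class of a resolution of $Z$ in $\Omega_*(\PP^{b-1})$ is
$\sum_{j\le s}\alpha_jH^{b-1-j}$, where $H$ is the hyperplane class,
$\alpha_j\in\LL_{s-j}$ and $\alpha_s=\deg Z$. As $s<2^h-1$, only the term
$(\deg Z)H^{b-1-s}$ survives over $\F_2$, and it vanishes unless
$s\le\ell(V)-1$. Finally, $H$ pulls back to $[q]$.
\end{proof}

\begin{sit}{\bf Monomial systems.}\label{systems}
Introduce variables $\lambda_1,\ldots,\lambda_c$ and put
$F=\sum\lambda_mf_m$. Quasi-smoothness means that $F$ has no critical point
with $x\ne0$ and $\lambda\ne0$. A {\em system} is a set $\cM$ of monomials
$\lambda_mx^\alpha$ with $\deg x^\alpha=d_m$ and $|\alpha|\ge2$. Its {\em
members} are the linear combinations $F$ of these monomials. We call $\cM$
{\em good} if it has a quasi-smooth member.

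A {\em support} is a union $\Sigma=I\cup I^*$ of a non-empty set $I$ of
coordinates on $\A^N$ and a non-empty set $I^*$ of $\lambda$'s. The points
whose set of non-zero coordinates is $\Sigma$ form the {\em torus} of $\Sigma$.
We call $\Sigma$ a {\em face} of $\cM$ if $\cM$ contains no monomial in the
variables of $\Sigma$. In this case let $\cN(\Sigma)$ be the set of variables
$\xi$ such that $\cM$ contains the product of $\xi$ and a monomial in $\Sigma$.
Let $l(\Sigma)$ be the number of $\lambda$'s in $\cN(\Sigma)$. Consider the
condition
\begin{equation}\label{face}
|\cN(\Sigma)|\ge|\Sigma|-1\qquad\text{or}\qquad l(\Sigma)\ge|I| .
\end{equation}
The next lemma is a version of the quasi-smoothness criterion of \cite{PST}.
\end{sit}

\begin{lem}\label{bertini}
\begin{enumerate}
\item[(a)] Every face of a good system satisfies \eqref{face}.
\item[(b)] If a support $\Sigma$ is not a face of $\cM$, or is a face
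satisfying \eqref{face}, then a general member of $\cM$ has no critical point
on the torus of $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Write $l=l(\Sigma)$. On the coordinate subspace $\A^I$, at most $l$ of the
$f_m$ are non-zero. The rows of the Jacobian matrix indexed by $I^*$ have there
at most $|\cN(\Sigma)|-l$ non-zero columns, and their entries vanish at $0$.
Hence the points of $V\cap\A^I$ where these rows are dependent form a non-empty
set of codimension at most $\max\{l,\,|\cN(\Sigma)|-|I^*|+1\}$ in $\A^I$. For a
quasi-smooth member this set is $\{0\}$, which gives \eqref{face}.

(b) Note that $F$ vanishes at its critical points. So if $\Sigma$ is not a
face, Bertini's theorem applies. Let $\Sigma$ be a face. On its torus the
derivatives $\p F/\p\xi$, $\xi\in\cN(\Sigma)$, are independently chosen general
members of base point free linear systems. Their common zero set is empty or
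has dimension $|\Sigma|-|\cN(\Sigma)|$. It is stable under a two-dimensional
torus acting with finite stabilizers, which comes from the grading and from
rescaling $\lambda$. So it is empty if $|\cN(\Sigma)|\ge|\Sigma|-1$. Likewise,
if $l(\Sigma)\ge|I|$, the $f_m$ have no common zero on the torus of $\A^I$.
\end{proof}

\begin{rem}\label{bilinear}
The same count applies to general bilinear forms in two sets of variables $R$
and $C$, each with a prescribed non-empty set of monomials. If there are at
least $|R|+|C|-1$ forms, they have no common zero with all coordinates
non-zero.
\end{rem}

\section{The criterion}\label{sec-crit}

We first prove Theorem \ref{main}(a) in the following form, which is stronger
by Lemma \ref{weights}(b):
\begin{equation}\label{strong}
\text{\em if $V$ is cylindrical, then $a+\ell(V)\ge c$.}
\end{equation}
It will follow from Propositions \ref{pole} and \ref{nopole}. Both use the
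following setup.

\begin{sit}{\bf Truncated loops.}\label{loops}
Fix a point $v\in V\setminus\{0\}$ and integers $e\ge1$ and $M\ge eD$. Let
$\cL$ be the affine space of $N$-tuples of Laurent polynomials
$$x_i(t)=\sum_{j=ew_i-M}^{ew_i}x_{ij}t^j .$$
We let $T$ act with weight $j$ on $x_{ij}$. For $ed_m-M\le j\le ed_m$ let
$f_{mj}$ be the coefficient of $t^j$ in $f_m(x(t))$. It has weight $j$, and it
is unchanged if terms of degree less than $ew_i-M$ are added to the $x_i(t)$.
Let $J\subseteq\cL$ be the zero scheme of all the $f_{mj}$.

We regard $v$ as a constant element of $J$, and put
$$\Lambda=\{x\in\cL: x_{i0}=v_i,\ x_{ij}=0\text{ for }j<0\}.$$
This is a representation of $T$ with origin $v$ and positive weights. Let $U$
be the set of points of $\cL$ where the $f_{mj}$ with $j\le0$ vanish and have
independent differentials. At $v$ these differentials are
$\sum_i(\p f_m/\p x_i)(v)\,dx_{ij}$, so $v\in U$. The $f_{mj}$ with $j\le0$
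vanish on $\Lambda$, and $T$ contracts $\Lambda$ to $v$. Hence we have a closed
embedding $\iota:\Lambda\hookrightarrow U$ of smooth varieties.

Choose $h$ with $2^h>\dim\Lambda+1\ge N+1$. Let $\varepsilon$ be the order of
the power series
$$\eu(\Lambda)=\prod_i\prod_{0<j\le ew_i}[j],$$
and choose $L>\varepsilon$. We define $\mu$ as the composition
$$\mu:\ K(J)\longrightarrow K(J\cap U)\xrightarrow{\ \iota^!\ }
K(J\cap\Lambda)\longrightarrow K(\Lambda)=\F_2[z]/(z^L).$$
\end{sit}

\begin{prop}\label{pole}
If $V$ is cylindrical, then for suitable $v$, $e$ and $M$ the image of $\mu$
contains an element not divisible by $z^\varepsilon$.
\end{prop}

\begin{proof}
Let $\p\ne0$ be a locally nilpotent derivation of $A$. Choose $g\in A$ with
$g_0=\p g\ne0$ and $\p g_0=0$, and a point $v\in V\setminus\{0\}$ with
$g_0(v)\ne0$. We may assume $g(v)=0$. Put $s=g/g_0$. Write the action as
$$E(\tau,x)=\Bigl(\sum_{j\le e}\frac{\tau^j}{j!}\,\p^jx_i\Bigr)_{i=1,\ldots,N},$$
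where $e\ge1$ is such that $\p^{e+1}x_i=0$ for all $i$. By the slice
construction \cite[\S1.1]{KPZ}, the map $\psi(x)=E(-s(x),x)$ is the projection
of the cylinder $\{g_0\ne0\}$ onto its base $\{s=0\}$. Its components are
$g_i/g_0^e$ with $g_1,\ldots,g_N\in\ker\p$. We represent $g$, the $g_i$ and the
$\p^jx_i$ by polynomials. Then the identities
\begin{equation}\label{ident}
f_m(\psi(x))=0,\qquad x=E(s(x),\psi(x))
\end{equation}
hold in $\kk[x][g_0^{-1}]$ modulo $(f_1,\ldots,f_c)$.

By the degree of a series in $t^{-1}$ we mean its largest exponent of $t$. Let
$S\subseteq J$ be the $T$-stable closed subscheme given by
\begin{equation}\label{S}
\deg g_i(x(t))\le0\quad(0\le i\le N),\qquad\deg g(x(t))\le1 .
\end{equation}
We take $M$ so large that these conditions, too, are unaffected by adding terms
of degree less than $ew_i-M$ to the $x_i(t)$.

\smallskip
{\em Step 1: $S$ is smooth at $v$ for $M\gg0$.}
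Let $(R,\fm)$ be a local Artinian $\kk$-algebra with residue field $\kk$. Call
a series {\em standard} if it has the form $\gamma=E(\tau,\gamma_0)$, where
$\tau\in t\,\fm[[t^{-1}]]$ and $\gamma_0\in V(R[[t^{-1}]])$ is congruent to $v$
modulo $\fm$. A standard series has degree at most $e$, lies on $V$ and
satisfies \eqref{S}. Since $V$ is smooth at $v$, standard series lift along
surjections of such algebras.

Write $\xi\approx\xi'$ if $\deg(\xi-\xi')\le C-M$, where $C$ denotes a constant
independent of $M$, of $R$ and of the points considered. This relation is
preserved when series of bounded degree are substituted into a fixed
polynomial. We use it only finitely many times, and take $M$ larger than all
the constants that occur.

Let $x\in S(R)$ be supported at $v$. Then $f_m(x)\approx0$. By \eqref{S},
$g_0(x)$ is a unit of $R[[t^{-1}]]$, we have $\psi(x)\in R[[t^{-1}]]^N$, and
$\tau=s(x)\in t\,\fm[[t^{-1}]]$. So \eqref{ident} gives
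$f_m(\psi(x))\approx0$ and $x\approx E(\tau,\psi(x))$. By Hensel's lemma there
is $\gamma_0\in V(R[[t^{-1}]])$, congruent to $v$ modulo $\fm$, with
$\gamma_0\approx\psi(x)$. Thus $x=\gamma+\eta$, where $\gamma=E(\tau,\gamma_0)$
is standard and $\eta\approx0$.

Now let $(R',\fm')\to(R,\fm)$ be a surjection whose kernel $\mathfrak a$
satisfies $\mathfrak a\fm'=0$. Lift $\gamma$ to a standard series $\gamma'$ and
$\eta$ to a series $\eta'\approx0$. Then $x'=\gamma'+\eta'$ satisfies
\eqref{S}, and $f_m(x')\approx0$. The coefficients $f_{mj}(x')$ lie in
$\mathfrak a$ and vanish for $j\ge0$. Adding to $x'$ a series $\xi$ with
coefficients in $\mathfrak a$ changes the value of any polynomial $P$ by
$dP(v)(\xi)$. As the $df_m(v)$ are independent, we can choose $\xi$ of negative
degree so that all the $f_{mj}(x'+\xi)$ vanish. This does not affect \eqref{S}.
So the truncation of $x'+\xi$ is a point of $S(R')$ lifting $x$, and Step 1
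follows.

\smallskip
{\em Step 2: the intersection with $\Lambda$.}
We have $T_vU=T_{\le0}\oplus T_v\Lambda$, where $T_{\le0}$ is the part of
non-positive weight. A vector $\sum\xi_jt^j\in T_vU$ is tangent to $S$ if and
only if $\xi_j$ is killed by all $df_m(v)$ and $dg_i(v)$ for $j\ge1$, and also
by $dg(v)$ for $j\ge2$. The common kernel of the $df_m(v)$ and $dg_i(v)$ is
spanned by the tangent vector $\p(v)$ to the orbit, and
$dg(\p(v))=g_0(v)\ne0$. Hence
$$T_vS=T_{\le0}\oplus\kk\cdot\p(v)\,t .$$
So $S$ is smooth and meets $\Lambda$ transversally in $U$ at $v$. Since $T$
contracts $\Lambda$ to $v$, the same holds at every point of
$\Gamma=S\cap\Lambda$. Thus $\Gamma$ is a smooth $T$-stable curve whose tangent
line at $v$ has weight $1$. By the graded Nakayama lemma, its ideal is
generated by $\dim\Lambda-1$ homogeneous functions, whose weights are those of
$\Lambda$ with one weight $1$ omitted.

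Let $\alpha\in K(J)$ be the class of an equivariant projective resolution of
the component of $S$ through $v$, chosen to be an isomorphism over the smooth
locus. Then $\mu(\alpha)=[\Gamma]$ is the image of the series $\eu(\Lambda)/z$,
which has order $\varepsilon-1$.
\end{proof}

\begin{prop}\label{nopole}
If $a+\ell(V)<c$, then every element of the image of $\mu$ is divisible by
$z^\varepsilon$.
\end{prop}

\begin{proof}
{\em Step 1: generators of $K(J)$.}
Consider the finitely many rational numbers $k\in[0,e]$ such that $kw_i\in\Z$
for some $i$. For each of them let
$$\cL_k=\{x\in\cL: x_{ij}=0\text{ for }j>kw_i\},\qquad J_k=J\cap\cL_k .$$
Fix $k>0$, and let $k'$ be the preceding number. Let $W_k\subseteq\A^N$ be the
subspace with the coordinates $x_i$ such that $kw_i\in\Z$. We let $T$ act on it
with the weights $kw_i$, and put $V_k=V\cap W_k$. The leading coefficients
$x_{i,kw_i}$ define an equivariant linear map $\rho:\cL_k\to W_k$ with kernel
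$\cL_{k'}$. On $\cL_k$ we have $f_{mj}=0$ for $j>kd_m$. If $kd_m\in\Z$ then
$f_{m,kd_m}=f_m\circ\rho$, and otherwise $f_m|_{W_k}=0$. So $J_k$ is the zero
scheme, in $\rho^{-1}(V_k)$, of the map
$$\varphi=(f_{mj})_{j<kd_m}.$$
Define $\Phi_k=\varphi^!\rho^*:K(V_k)\to K(J_k)$.

Say that $x_{ij}$ has {\em depth} $kw_i-j$ and that $f_{mj}$ has depth
$kd_m-j$. Over a point $p\in V_k\setminus\{0\}$, an equation of depth
$\delta>0$ has the form
$$f_{mj}=\sum_i\frac{\p f_m}{\p x_i}(p)\,x_{i,kw_i-\delta}
+(\text{a polynomial in coordinates of depth}<\delta).$$
No term of $df_m(p)$ is lost here. Indeed, if $(\p f_m/\p x_i)(p)\ne0$, then
$k(d_m-w_i)$ is a non-negative integer. So $kw_i-\delta=j-k(d_m-w_i)$ is an
integer, and it is at least $ed_m-M-e(d_m-w_i)=ew_i-M$. By quasi-smoothness,
the equations of depth $\delta$ are therefore independent affine-linear
equations in the coordinates of depth $\delta$.

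It follows that $\varphi$ is smooth on the fibres of $\rho$ over
$V_k\setminus\{0\}$, and that $J_k\setminus J_{k'}\to V_k\setminus\{0\}$ is a
tower of torsors under equivariant vector bundles. Over $V_k\setminus\{0\}$ the
map $\Phi_k$ is the pull-back along this tower. By \ref{theory}(ii) and (iii),
$K(J_k)$ is generated by the images of $\Phi_k$ and of $K(J_{k'})$. Hence
$K(J)$ is generated by the images of $K(J_0)$ and of the $\Phi_k$ with $k>0$.

\smallskip
{\em Step 2: the values of $\mu$.}
We have $J_0\cap\Lambda=\{v\}$. So $\mu$ sends the classes coming from $J_0$ to
multiples of $\eu(\Lambda)$, as required.

Let $k>0$, let $\beta\in K(V_k)$, and let $\bar\beta\in K(W_k)=\F_2[z]/(z^L)$
be its push-forward. Write $\varphi=(\varphi_+,\varphi_-)$ according as $j>0$
or $j\le0$. As $k>0$, the map $\varphi_-$ consists of all the equations of $U$.
Hence $\iota^!\varphi_-^!$ is the Gysin map along $\Lambda\hookrightarrow\cL$.
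The class $\rho^*\beta$ is pulled back along the projection $\cL\to\Lambda$
that forgets the coordinates with $j\le0$, and $\Lambda\hookrightarrow\cL$ is a
section of this projection. So $\iota^!\varphi_-^!\rho^*\beta$ is the pull-back
of $\beta$ along the linear projection $\Lambda\cap\cL_k\to W_k$. Applying
$\varphi_+^!$ and pushing forward to $\Lambda$, we get by \ref{theory}(i) and
(iv)
\begin{equation}\label{value}
\mu(\Phi_k\beta)=\bar\beta\cdot\prod_m\prod_{0<j<kd_m}[j]\cdot
\prod_i\prod_{kw_i<j\le ew_i}[j].
\end{equation}
It suffices to find $\sigma\ge0$ such that $z^\sigma$ divides $\bar\beta$ and
\begin{equation}\label{goal}
\sigma+\sum_m\sum_{0<j<kd_m}o(j)\ \ge\ \sum_i\sum_{0<j\le kw_i}o(j).
\end{equation}

\smallskip
{\em Step 3: the dominant power of $2$.}
Some $kw_i$ is a positive integer and all weights are less than $D$, so $kD>1$.
Let $q\ge1$ be the power of $2$ with $kD/2\le q<kD$, and put $\theta=q/k$. Then
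$D/2\le\theta<D$. Every $j$ in \eqref{goal} is less than $2q$. By
\eqref{order}, $o(j)\le o(q)/2^h$ unless $j=q$. Since $2^h>\dim\Lambda$, the
terms with $j\ne q$ on the right add up to less than $o(q)$. The term $o(q)$
occurs $c_\theta$ times on the left and $a_\theta$ times on the right, where
$$c_\theta=\#\{m:d_m>\theta\}\ge1,\qquad a_\theta=\#\{i:w_i\ge\theta\}.$$
So \eqref{goal} holds as soon as
\begin{equation}\label{last}
\sigma\ge(a_\theta-c_\theta+1)\,o(q).
\end{equation}

Suppose $\theta>D/2$. If $a_\theta>0$, then $c_\theta=c>a\ge a_\theta$ by Lemma
\ref{weights}(a). If $a_\theta=0$, then again $c_\theta>a_\theta$. So
\eqref{last} holds with $\sigma=0$.

Suppose $\theta=D/2$, so that $a_\theta=a+b$. Then $W\subseteq W_k$, and $T$
acts on $W$ with weight $q$. The Gysin map along $W\hookrightarrow W_k$ shows
that $\bar\beta$ lies in the image of $K(V\cap W)\to K(W)$. By Lemma \ref{half}
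we can take $\sigma=(b-\ell(V))\,o(q)$. Then \eqref{last} becomes
$a+\ell(V)<c_\theta$. This is clear if $a+\ell(V)=0$. Otherwise $c_\theta=c$ by
Lemma \ref{weights}(a), and it is our assumption.
\end{proof}

Propositions \ref{pole} and \ref{nopole} give \eqref{strong}, and hence Theorem
\ref{main}(a). We turn to the construction of cylinders.

\begin{sit}{\bf Split quasicones.}\label{split}
The $f_m$ are affine-linear in the $a$ variables of weight greater than $D/2$,
say $x_1,\ldots,x_a$. If $a>c$, their $c\times a$ matrix of coefficients kills
a non-zero vector $(\xi_i)$ over the subring of $A$ generated by the other
variables. Then $\sum\xi_i\,\p/\p x_i$ is a non-zero locally nilpotent
derivation of $A$. So for (b) and (c) we may assume $a\le c\le\nu$.

We call $V$ {\em split} if it contains a coordinate subspace $X$ of dimension
$c$ whose weights are all at least $D/2$. We then denote the coordinates on $X$
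by $x_1,\ldots,x_c$ and the others by $y_1,\ldots,y_n$. For degree reasons
$$f_m=\sum_{i=1}^cP_{mi}(y)\,x_i+P_m(y).$$
We order the equations and variables so that $d_1\le\cdots\le d_c$ and
$w_1\ge\cdots\ge w_c$, and put $u_k=d_k-w_k$. The entries of the upper left
$k\times k$ submatrix of $(P_{mi})$ have degree at most $u_k$. So a variable of
weight $u_k$ can occur in them only as a linear term. We call $V$ {\em
triangular} if, for each $k\le c$, the variable $y_k$ has weight $u_k$ and
occurs in $P_{kk}$, but in no other entry of this submatrix.
\end{sit}

\begin{lem}\label{hopf}
Let $V$ be split. For $\lambda\in\kk^c$ and $p\in X$ consider the linear form
$B(\lambda,p)=\sum_{m,i}\lambda_mp_i\,dP_{mi}(0)$ in $y$. For any non-zero
subspaces $R\subseteq\kk^c$ and $C\subseteq X$, the span of $B(R,C)$ has
dimension at least $\dim R+\dim C-1$. In particular, $n\ge2c-1$.
\end{lem}

\begin{proof}
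We have $B(\lambda,p)=\sum\lambda_m\,df_m(p)$, which is non-zero if $\lambda$
and $p$ are. So the projectivized kernel of $B$ on $R\otimes C$ misses the
Segre variety, whose dimension is $\dim R+\dim C-2$.
\end{proof}

\begin{lem}\label{triangular}
A triangular quasicone is cylindrical.
\end{lem}

\begin{proof}
Let $\Delta_k$ be the upper left $k\times k$ minor of $(P_{mi})$, with
$\Delta_0=1$. Then $\Delta_k=\kappa_k\Delta_{k-1}y_k+\Delta'_k$, where
$\kappa_k\in\kk^\times$, and $\Delta_{k-1}$, $\Delta'_k$ do not involve
$y_k,\ldots,y_c$. On the principal open set $\Delta_1\cdots\Delta_c\ne0$ we can
solve the equations for $x_1,\ldots,x_c$, and replace the coordinates
$y_1,\ldots,y_c$ by $\Delta_1,\ldots,\Delta_c$. So this set is isomorphic to
$\Gm^c\times\A^{n-c}$. Finally, $n>c$ because $n\ge2$ and $n\ge2c-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
We have $r\le2$. A non-empty smooth complete intersection $Q$ of one or two
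quadrics contains a linear space of dimension $\lfloor\frac12\dim Q\rfloor$,
see \cite{Re}. Since $\nu\ge c$, the cone $V\cap W$ contains a vector subspace
of dimension $c-a$. Together with the coordinates of weight greater than $D/2$
it spans a subspace $X\subseteq V$. So $V$ is split in suitable coordinates.

Grade $\kk^c$ by the degrees $d_m$. Starting with $R_c=\kk^c$ and $C_c=X$, we
construct decreasing chains of graded subspaces $R_k$ and $C_k$ of dimension
$k$. Let $R$ be the part of $R_k$ of largest degree and $C$ the part of $C_k$
of smallest weight. There is a homogeneous vector $\xi_k$ in the $y$-space such
that the bilinear form $B_k=B(\cdot,\cdot)(\xi_k)$ has rank one on $R\times C$.
This is clear if $\dim R=1$. If $\dim R=2$, fix a non-zero $\lambda\in R$. By
Lemma \ref{hopf} we can choose $\xi_k$ killed by $B(\lambda,C)$ but not by
$B(R,C)$.

For degree reasons $B_k$ has rank one on $R_k\times C_k$ as well. Let $R_{k-1}$
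and $C_{k-1}$ be its left and right kernels there. The $\xi_k$ are linearly
independent, since on $R_k\times C_k$ we have $B_k\ne0$ and $B_{k'}=0$ for
$k'>k$. Choose homogeneous bases of $\kk^c$ and $X$ adapted to the two flags,
and complete $\xi_1,\ldots,\xi_c$ to a homogeneous basis of the $y$-space. In
these bases $V$ is triangular, and Lemma \ref{triangular} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Take for $x_1,\ldots,x_c$ the $a$ coordinates of weight greater than $D/2$ and
$c-a$ coordinates of weight $D/2$, ordered as in \ref{split}. The system
$\cM_0$ of all monomials allowed in \ref{systems} is good. We delete monomials
from it in two steps, and obtain a good system whose general member is
triangular. By Lemma \ref{triangular} this proves (c). We write $\cN_i$ for the
sets $\cN$ attached to $\cM_i$.

\smallskip
{\em Step 1.}
Let $R$ be the set of $\lambda_m$ with $d_m=D$. Let $C$ and $G$ be the sets of
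$x$'s and of $y$'s of weight $D/2$. Let $\cM_1$ be obtained from $\cM_0$ by
deleting the monomials $\lambda xx'$ with $\lambda\in R$ and $x,x'\in C$. Its
quasi-smooth members are split. To show that it is good we may assume
$C\ne\emptyset$. Then $\nu\ge c$ means that $|G|\ge|R|+|C|-1$. By Lemma
\ref{bertini}(b), it is enough to exclude critical points on the torus of each
face $\Sigma$ of $\cM_1$.

Suppose that $\Sigma$ misses $C$ or meets $G$. In the second case it misses
$R$, and $R\subseteq\cN_1(\Sigma)$, because of the monomials $\lambda y^2$. In
both cases $\Sigma$ is a face of $\cM_0$ with $\cN_0(\Sigma)=\cN_1(\Sigma)$, so
it satisfies \eqref{face}.

Suppose that $\Sigma$ meets $C$ and misses $G$ and $R$. Replace the variables
from $C\cup G$ in any monomial by an element of $\Sigma\cap C$. This shows that
$\Sigma'=\Sigma\cup C\cup G$ is a face of $\cM_0$ with
$\cN_0(\Sigma')\subseteq\cN_1(\Sigma)\cup R$. As $|G|\ge|R|$, condition
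\eqref{face} for $\Sigma'$ implies \eqref{face} for $\Sigma$.

Suppose finally that $\Sigma$ meets $C$ and $R$, and let $x\in\Sigma\cap C$. If
$\cM_1$ contains $y\omega$, with $y\in G$ and $\omega$ a monomial in $\Sigma$,
then $x\omega$ must have been deleted. So on the torus of $\Sigma$ the
derivatives $\p F/\p y$, $y\in G$, are general bilinear forms in $\Sigma\cap R$
and $\Sigma\cap C$. They have no common zero by Remark \ref{bilinear}. Thus
$\cM_1$ is good.

\smallskip
{\em Step 2.}
Divide the $\lambda$'s into {\em classes} by degree, and the $x$'s and the
$y$'s, separately, into classes by weight. The system $\cM_1$ is stable under
replacing a factor of a monomial by a variable of the same class. The {\em
block} of an index $k\le c$ is the triple $(R,C,G)$ formed by the class of
$\lambda_k$, the class of $x_k$, and the class of $y$'s of weight $u_k$. By
Step 1 and Lemma \ref{hopf},
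\begin{equation}\label{block}
|G|\ge|R|+|C|-1 .
\end{equation}
If $u_k=u_{k'}$, then $d_k=d_{k'}$ and $w_k=w_{k'}$ by our ordering. So
distinct blocks have distinct classes $G$. By \eqref{block} we can number the
$y$'s so that $y_k$ has weight $u_k$ for $k\le c$. Let $\cM_2$ be obtained from
$\cM_1$ by deleting the monomials
$$\lambda_mx_iy_k,\qquad m,i\le k\le c,\quad(m,i)\ne(k,k).$$
Each of them has its three factors in the block of $k$. A general member of
$\cM_2$ has the triangular shape, so it remains to show that $\cM_2$ is good.

Let $\Sigma$ be a face of $\cM_2$. Suppose that $\Sigma$ meets two classes of a
block. Call an element $\xi$ of the third class {\em lost} if all the products
$\xi\xi'\xi''$, with $\xi'$ and $\xi''$ elements of $\Sigma$ in the two
classes, have been deleted. We record two estimates.
\begin{enumerate}
\item[(1)] Let $\Sigma$ meet $R$ and $C$. A lost element of $G$ is some $y_k$
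with $k\le c$, and then $\lambda_k\notin\Sigma$ or $x_k\notin\Sigma$.
\item[(2)] Let $\Sigma$ meet $R$ and $G$. Then at most $|G\setminus\Sigma|$
elements of $C$ are lost. The same holds with $R$ and $C$ interchanged.
\end{enumerate}
The first is clear. For the second, suppose that some element is lost. Then
$\Sigma\cap G$ consists of variables $y_k$ with $k\le c$; let $k_0$ be their
smallest index. We have $|\Sigma\cap G|\le\#\{x_i\in C:i\ge k_0\}$, so by
\eqref{block}
$$|G\setminus\Sigma|\ge|R|-1+\#\{x_i\in C:i<k_0\}.$$
A lost $x_i$ has $i\le k_0$. If $x_{k_0}$ is lost, then
$\lambda_{k_0}\notin\Sigma$, and so $|R|\ge2$. This proves (2).

Assume first that $\Sigma$ meets all three classes of some block, and let
$y'\in\Sigma\cap G$. If $\cM_2$ contains $y\omega$, with $y\in G$ and $\omega$
a monomial in $\Sigma$, then $y'\omega$ must have been deleted. So on the torus
of $\Sigma$ the derivatives $\p F/\p y$, $y\in G$, are bilinear forms in
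$\Sigma\cap R$ and $\Sigma\cap C$. By (1) and \eqref{block}, at least
$|\Sigma\cap R|+|\Sigma\cap C|-1$ of them are non-zero. They have no common
zero by Remark \ref{bilinear}.

Assume now that $\Sigma$ meets at most two classes of each block. Then the
union $\Sigma'$ of all the classes that meet $\Sigma$ is a face of $\cM_1$.
Every element of $\cN_1(\Sigma')\setminus\cN_2(\Sigma)$ is lost for some block.
To a lost $y_k$ we assign $\lambda_k$ or $x_k$ as in (1). To the lost elements
of $R$ or $C$ we assign distinct elements of $G\setminus\Sigma$ as in (2).
Different blocks have different indices $k$ and different classes $G$. So we
get an injection
$$\cN_1(\Sigma')\setminus\cN_2(\Sigma)\hookrightarrow\Sigma'\setminus\Sigma$$
which sends $\lambda$'s to coordinates. Hence either inequality \eqref{face}
for $\Sigma'$ implies the same inequality for $\Sigma$. By Lemma \ref{bertini},
$\cM_2$ is good.
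\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Final remarks and examples}\label{sec-final}

\begin{proof}[Proof of Corollary \ref{proj}]
Since $Y$ is well formed, $\Gm$ acts freely on $V$ in codimension one. In this
situation $V$ is cylindrical if and only if $Y$ contains a polar cylinder. This
is the criterion of \cite{KPZ}, in the form given in \cite[Theorem 1.2]{CDa}.
If $\nu\ge c$, then there is a split quasicone of the type of $V$: it is $V$
itself if $a\ge c$, and it is given by the proof of Theorem \ref{main}(c)
otherwise. So $\dim Y=n-1\ge2c-2$ by Lemma \ref{hopf}. In particular,
$\nu\ge c$ and $\dim Y\le3$ force $c\le2$. Now (a) and (b) follow from Theorem
\ref{main}.

If $\dim Y\ge3$, then $A$ is factorial by Grothendieck's theorem
\cite[Exp.~XI]{SGA2}. Any cylinder contains an affine one. The complement of
the latter is a divisor, hence the zero set of a homogeneous element of $A$,
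and so this cylinder is polar.
\end{proof}

\begin{exa}[{\em Codimension two}]
For $c=2$, the quasicone $V$ is cylindrical if and only if
$$a\ge2,\qquad\text{or}\qquad a=1\text{ and }b\ge r+1,
\qquad\text{or}\qquad b\ge r+3 .$$
For instance, let $m,s\ge2$. Every quasi-smooth complete intersection
$$Y_{2m,2m}\subseteq\PP(1^s,m,m,2m-1)$$
has a rigid cone, since $\nu=1$. These are Fano varieties of dimension $s$ and
index $s-1$; for $s=2$ compare \cite{KKW}. If one more coordinate of weight $m$
is added, then $\nu=2$, and every quasi-smooth member is cylindrical.
\end{exa}

\begin{exa}[{\em Intersections of quadrics}]\label{quadrics}
If all weights equal $1$, then $\nu=0$ unless $D=2$. For an intersection $Y$ of
$c$ quadrics, $\nu=1+\lfloor\frac12\dim Y\rfloor$. So there is a cylindrical
smooth complete intersection of $c$ quadrics of dimension $s\ge1$ if and only
if $s\ge2c-2$. Thus the bound in Corollary \ref{proj}(a) is sharp for every
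$c\ge2$.

By \eqref{strong}, a cylindrical $Y$ contains a subvariety of odd degree and of
dimension $c-1$. Let $\kk=\mathbb C$ and $c=3$, with $Y\subseteq\PP^7$. By the
Noether--Lefschetz theorem, every surface on a very general such fourfold has
degree divisible by $8$. So this type contains both rigid and cylindrical
cones.
\end{exa}

\begin{exa}[{\em Hypersurfaces}]
For $c=1$, the quasicone $V$ is cylindrical if and only if $a\ge1$ or $b\ge2$.
For a Pham--Brieskorn hypersurface $x_1^{k_1}+\cdots+x_N^{k_N}=0$ with $N\ge3$
and all $k_i\ge2$, we have $a=0$ and $b=\#\{i:k_i=2\}$. So it is rigid exactly
when at most one exponent equals $2$, as conjectured in \cite{KZ,FZ}. Likewise,
no smooth cubic hypersurface of dimension at least $3$ contains a cylinder,
which answers the question on cubic fourfolds raised in \cite{CPPZ}.
\end{exa}

\begin{rem}
Let $\nu<c$, and let $V'\subseteq\A^N$ be given by equations $f_m=f'_m$, where
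the $f'_m$ are arbitrary polynomials of weighted degree less than $d_m$. The
graded ring of $\cO(V')$ for the degree filtration is $A$. A non-zero locally
nilpotent derivation of $\cO(V')$ would induce one on $A$, see \cite{Fr}. Hence
$V'$ is rigid as well.
\end{rem}

\end{document}
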